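\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\tU}{\widetilde U}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\TV}{\operatorname{TotVar}}
\newcommand{\Lone}{{\bf L}^1}

\title{Lipschitz Stability of Large BV Solutions\\ in Nearly Isothermal Gas Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-dimensional Euler equations of a polytropic gas, and the isentropic $p$-system, for an adiabatic exponent $\gamma$ close to $1$. In this regime Nishida and Smoller, and Liu, constructed global entropy solutions for data of large amplitude and large total variation. A Lipschitz semigroup on such data was obtained by Colombo and Risebro in the isothermal case $\gamma=1$.

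We prove that, for any bound $M$ on the data and all $\gamma$ sufficiently close to $1$, both systems generate an $\Lone$-Lipschitz semigroup, with a constant independent of time and of $\gamma$. Every entropy solution that obeys the bound $M$ is a trajectory of this semigroup. The proof uses a Lyapunov functional with exponential weights, of the kind introduced by Ancona, Caravenna and Christoforou for granular flow. The smallness that such a functional requires is obtained by cutting the time axis into a bounded number of periods with few interactions.
\end{abstract}

{\small\noindent\textit{Keywords:} Euler equations; large $BV$ data; $\Lone$ stability; front tracking; Lyapunov functional.

\noindent\textit{2020 MSC:} 35L65; 35Q31; 76N10; 35B35.}

\tableofcontents

\section{Introduction}

In Lagrangian coordinates, the motion of a polytropic gas with specific volume $v$, velocity $u$, pressure $p$ and internal energy $e=pv/(\gamma-1)$ is governed by the conservation of mass, momentum and energy. Choose units in which the reference value of $pv$ is $1$, and write $e=q+1/(\gamma-1)$. The equations become
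\begin{equation}\label{euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad \big(q+\tfrac12u^2\big)_t+(pu)_x=0,
\end{equation}
with $p=(1+(\gamma-1)q)/v$. It is convenient to allow the pressure laws
\begin{equation}\label{law}
p=P(v,q)\doteq(1+\mu_1q)\,v^{-1-\mu_2},\qquad \mu\doteq|\mu_1|+|\mu_2|\ \text{ small}.
\end{equation}
The polytropic gas corresponds to $(\mu_1,\mu_2)=(\gamma-1,0)$. For $(\mu_1,\mu_2)=(0,\gamma-1)$ the first two equations decouple and form the isentropic system
\begin{equation}\label{psys}
v_t-u_x=0,\qquad u_t+(v^{-\gamma})_x=0.
\end{equation}
We write \eqref{euler} as $U_t+f(U)_x=0$, with $U=(v,u,q+u^2/2)$. The first and third characteristic fields are genuinely nonlinear, and the second is linearly degenerate with speed $0$.

Nishida~\cite{N} proved global existence for \eqref{psys} with $\gamma=1$ and arbitrary BV data away from the vacuum. For $\gamma$ close to $1$, depending on the size of the data, this was extended to \eqref{psys} by Nishida and Smoller~\cite{NS}, and to the full system by Liu~\cite{Liu} and Temple~\cite{T}. These works use Glimm's scheme; a front tracking proof is given in~\cite{AsC}. None of them addresses the dependence of the solution on the data.

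For small total variation, Lipschitz dependence in $\Lone$ was established by a homotopy method in~\cite{BC1,BCP}, by a Lyapunov functional in~\cite{LY,BLY}, and by vanishing viscosity in~\cite{BiB}. For large data it is known for Temple systems~\cite{BaB} and for small perturbations of a stable Riemann solution~\cite{BC2,LT,Le}. The latter results also give well-posedness for large BV data on a time interval that depends on the individual datum. The result closest to ours is due to Colombo and Risebro~\cite{CR}, who used the homotopy method to construct a Lipschitz semigroup for the $2\times2$ isothermal system with large data. Cheng~\cite{Ch} proved that these isothermal solutions are also stable in a larger class of weak solutions. In~\cite{CKXZ} a semigroup of this kind is used to compare flows with $\gamma>1$ to their isothermal limit. To our knowledge, it has remained open whether the solutions of Nishida--Smoller and of Liu themselves form a Lipschitz semigroup.

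We answer this question. Given $M$, we find $\mu_0>0$ and $L$ such that, if $\mu\le\mu_0$ and the data $(\log v,u,q)$ have supremum norm and total variation at most $M$, then
\begin{equation}\label{goal}
\|U(t)-\tU(t)\|_{\Lone}\le L\,\|U(0)-\tU(0)\|_{\Lone}\qquad\text{for all }t\ge0 .
\end{equation}
The data may contain strong shocks and rarefactions in any number and arrangement compatible with the bound $M$.

Our starting point is the work of Ancona, Caravenna and Christoforou~\cite{ACC} on granular flow. They handle large total variation by replacing the affine weights of~\cite{BLY} with exponentials, and by placing the whole Glimm functional in the exponent. We follow this idea and use
\[
\Phi=\sum_{i=1}^3\int W_i\,|z_i|\,dx,
\]
where the $z_i$ are the components of $\tU-U$ in the eigenbasis of an averaged matrix, as in Hu and LeFloch~\cite{HL}. The difficulty with exponential weights is that the ratios $W_i/W_j$ may be huge, while every front transfers part of $z_j$ to $z_i$. In~\cite{ACC} this transfer is controlled because the states stay near the lines of linear degeneracy. No such smallness is available here. We proceed as follows.
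\begin{enumerate}
\item[(i)] All the weights share one exponential factor, which decreases whenever a characteristic crosses an acoustic front of another family. This factor may be very large, but it does not affect the ratios.
\item[(ii)] The factor that accounts for fronts of the same family depends only on the \emph{difference} between the wave distributions of $U$ and $\tU$. We show that this difference is locally small during any period with few interactions, except near the two ends of the period.
\item[(iii)] The end layers have a duration comparable with $\|U-\tU\|_{\Lone}$, so they cost only a bounded factor. The Glimm functional bounds the number of periods in terms of $M$.
\end{enumerate}
Several other ingredients adapt known ideas. The special weight between corresponding large shocks goes back to~\cite{LT}. The extra weight of shocks in the Glimm functional, and the storage of waves in stationary jumps, are modelled on~\cite{AC,ABCD}. Lemma~\ref{L:geom}(a) is a version of the decay of positive waves~\cite{GL,BC3}. The uniqueness proof follows Bressan and De Lellis~\cite{BDL}.

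One step uses compactness, so $\mu_0(M)$ is not explicit. In particular, we do not recover the quantitative condition of~\cite{NS,Liu}, in which $\gamma-1$ is inversely proportional to the total variation. As in~\cite{Liu}, the variation of the temperature $pv$ is of order $\gamma-1$.

The paper is organized as follows. Section~\ref{S2} describes the approximate solutions and states the results. Section~\ref{S3} contains the interaction estimates and the structure of a solution during a period with few interactions. The stability estimate is proved in Section~\ref{S4}, and uniqueness in Section~\ref{S5}. The compactness argument is given in Appendix~\ref{SA}.

\section{Preliminaries and main results}\label{S2}

Fix $M\ge1$. Let $\cD_M$ be the set of functions $U$ such that $(\log v,u,q)$ has supremum norm and total variation at most $M$, and $U-U(\pm\infty)\in\Lone(\R_\pm)$. We put $w\doteq(\log p,u)$. All states will lie in a compact set of the coordinates $(w,q)$ that depends only on $M$ (Lemma~\ref{L:glimm}), and $\mu$ is small in terms of this set. The symbols $C$, $c>0$ and $\cO(1)$ denote quantities controlled by $M$ alone. Brackets $[\,\cdot\,]$ denote the right value minus the left value at a jump.

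\subsection{Averaged matrix and wave curves}

Given two states $U,\tU$, write $\Delta g=g(\tU)-g(U)$. Let $\bar p,\bar u$ be arithmetic means, and let $\bar P_v,\bar P_q$ be the averages of $P_v,P_q$ on the segment joining the two states in the $(v,q)$-plane. Define
\begin{equation}\label{z}
a(U,\tU)\doteq\sqrt{\bar p\bar P_q-\bar P_v},\qquad
z_1\doteq\frac12\Big(\Delta u-\frac{\Delta p}a\Big),\quad
z_2\doteq\Delta q+\bar p\,\Delta v,\quad
z_3\doteq\frac12\Big(\Delta u+\frac{\Delta p}a\Big).
\end{equation}
Since $\Delta p=-a^2\Delta v+\bar P_qz_2$, we obtain Roe's decomposition~\cite{R}
\begin{equation}\label{roe}
\Delta U=\sum_iz_i{\bf r}_i,\qquad \Delta f=\sum_i\lambda_iz_i{\bf r}_i,\qquad(\lambda_1,\lambda_2,\lambda_3)=(-a,0,a),
\end{equation}
where
\[
{\bf r}_1=\Big(\frac1a,\,1,\,\bar u-\frac{\bar p}a\Big),\qquad
{\bf r}_2=\Big(\frac{\bar P_q}{a^2},\,0,\,1-\frac{\bar p\bar P_q}{a^2}\Big),\qquad
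{\bf r}_3=\Big(-\frac1a,\,1,\,\bar u+\frac{\bar p}a\Big).
\]
The functions $\bar P_q$ and $a-\sqrt{p\tilde p}$ are smooth and vanish for $\mu=0$. Hence they are $\cO(1)\mu$, together with their derivatives with respect to the states. In particular $\sum_i|z_i|$ is equivalent to $|\Delta U|$. For $\tU=U$ the $\lambda_i$ are the characteristic speeds $\lambda_i(U)$. We fix $\hat\lambda$ strictly larger than all values of $a$.

An $i$-wave of size $\sigma$, for $i=1,3$, is defined by $[\log p]=(i-2)\sigma$. It is a rarefaction if $\sigma\ge0$ and a shock if $\sigma<0$, and its strength is $|\sigma|$. A contact has $[w]=0$ and size $[q]$. For $\mu=0$ the three wave curves are translations in $(w,q)$, by the vectors
\begin{equation}\label{curves}
\big(-\sigma,H(\sigma),-\hat H(\sigma)\big),\qquad(0,0,\sigma),\qquad\big(\sigma,H(\sigma),\hat H(\sigma)\big).
\end{equation}
Here $H(\sigma)=\hat H(\sigma)=\sigma$ for $\sigma\ge0$, while $H(\sigma)=2\sinh(\sigma/2)$ and $\hat H(\sigma)=\sinh\sigma$ for $\sigma\le0$. As $H'\ge1$, every Riemann problem has a unique solution. By the implicit function theorem and the second order contact of shock and rarefaction curves, the same is true on compact sets for small $\mu$. The wave curves and the sizes in the Riemann solution are $C^{2,1}$ functions of all their arguments, including $\mu_1,\mu_2$.

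The entropy $S$ is defined by $(1+\mu_1q)\,dS=dq+p\,dv$. An \emph{entropy solution} is a weak solution with $S_t\ge0$. Along a Hugoniot curve $[S]$ vanishes to third order, so $[S]=\sinh b-b+\cO(1)\mu|b|^3$ with $b=[\log p]$. The admissible jumps are therefore exactly the shocks and contacts above. When $\mu_1=0$, the condition $S_t\geq0$ is the usual energy inequality for \eqref{psys}.

\subsection{Approximate solutions}

A \emph{configuration} is a finite ordered list of fronts, with constant states between them. There are two kinds of fronts.
\begin{itemize}
\item A \emph{moving $i$-front}, $i=1,3$, is an $i$-wave travelling with speed $\dot x=\lambda_i(U^\ell,U^r)$.
\item A \emph{standing front} is an arbitrary jump with speed $0$. Let $\tau=(\tau_1,\tau_2,\tau_3)$ be the sizes in its Riemann solution. Its strength is $|\tau|=\sum|\tau_j|$, and we call $\tau_1,\tau_3$ \emph{dormant waves}.
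\end{itemize}
Several fronts may have the same position. The states between them are then regarded as occupying intervals of length zero. When two solutions are compared, their coincident fronts are ordered arbitrarily. From \eqref{curves}, for a moving $i$-front of size $\sigma\neq0$,
\begin{equation}\label{lax}
c\le\frac{\dot x-\lambda_i(U^\ell)}\sigma\le C,\qquad c\le\frac{\lambda_i(U^r)-\dot x}\sigma\le C .
\end{equation}

Two neighbouring fronts interact when they have the same position and the left one is faster. Simultaneous interactions are performed one after the other, from the left. The rules are as follows.
\begin{enumerate}
\item[(I1)] A moving front that meets a standing front crosses it and keeps its size.
\item[(I2)] A $3$-front and a $1$-front cross and keep their sizes.
\item[(I3)] Two $i$-fronts of sizes $\sigma',\sigma''$ merge into one of size $\sigma=\sigma'+\sigma''+\rho$, where
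\begin{equation}\label{rho}
\varphi(\rho)\doteq H(\sigma'+\sigma''+\rho)+H(\rho)-H(\sigma')-H(\sigma'')=0 .
\end{equation}
By \eqref{lax}, at least one of the two incoming fronts is a shock.
\end{enumerate}
In each case the outgoing $1$-front starts from the leftmost state and the outgoing $3$-front ends at the rightmost state. The rest of the jump is assigned to one standing front. Equation \eqref{rho} says that $\rho$ is the size of the reflected wave when $\mu=0$. There is one further type of event, which depends on a parameter $\nu>0$.
\begin{enumerate}
\item[(R)] At a \emph{release}, every standing front is replaced by the three waves of its Riemann solution. Then all rarefactions are split into equal parts of size at most $\nu/(N+1)$, where $N$ is the number of moving shocks.
\end{enumerate}
Let $V_d$ be the total strength of the dormant waves. If $V_d>\nu$ after the interactions at some instant, a release is performed. Finitely many additional releases are allowed. Configurations are taken right continuous in time.

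\subsection{Glimm functional}

List all acoustic waves, moving or dormant, from left to right. Let $V$ be their total strength and $V^-$ that of the shocks among them. Let $Q=\sum|\sigma\sigma'|$, summed over the approaching pairs in this list. A pair is approaching if it consists of a $3$-wave on the left of a $1$-wave, or of two waves of one family of which at least one is a shock. Let $V_2=\sum|\tau_2|$. Finally, let $Q_s=\sum|\sigma||\tau|$, summed over the pairs formed by a moving front and a standing front towards which it travels. We set
\begin{equation}\label{G}
\cG\doteq V+\xi V^-+k_1Q+k_2(V_d+V_2)+k_3Q_s ,
\end{equation}
with constants $\xi,k_1,k_2,k_3\in(0,1]$ fixed in Section~\ref{S3}.

A piecewise constant function in $\cD_{2M}$, regarded as a configuration of standing fronts, has total strength at most some $M_1=M_1(M)$. It therefore satisfies $\cG\le G_*\doteq3M_1+M_1^2$. A configuration is \emph{admissible} if $\cG\le G_*$ and $|(w,q)(-\infty)|\le3M$.

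A \emph{$\nu$-approximate solution} is an evolution by the above rules that starts from an admissible configuration with
\begin{equation}\label{nu}
V_d\le\nu,\qquad\text{every moving rarefaction has size at most }\nu/(N+1).
\end{equation}
Condition \eqref{nu} can always be achieved by an initial release.

\subsection{Main results}

\begin{theorem}\label{T:stab}
Given $M\geq1$, there exist $\mu_0,\nu_0,L>0$ with the following property. If $\mu\le\mu_0$ and $\nu\le\nu_0$, any two $\nu$-approximate solutions satisfy
\[
\|U(t)-\tU(t)\|_{\Lone}\le L\big(\|U(0)-\tU(0)\|_{\Lone}+\nu t\big)\qquad\forall\,t\ge0 .
\]
\end{theorem}

\begin{theorem}\label{T:semi}
Given $M\geq1$, there exist $\mu_0,M',L>0$ with the following property. For $\mu\le\mu_0$ there are an $\Lone$-closed domain $\cD$, with $\cD_{2M}\subset\cD\subset\cD_{M'}$, and a semigroup $\cS:[0,\infty)\times\cD\to\cD$ such that:
\begin{enumerate}
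\item[(i)] $\|\cS_tU-\cS_s\tU\|_{\Lone}\le L\big(\|U-\tU\|_{\Lone}+|t-s|\big)$ for all $U,\tU\in\cD$ and $s,t\ge0$.
\item[(ii)] Every trajectory is an entropy solution of \eqref{euler}--\eqref{law}.
\item[(iii)] If $U\in\cD_{2M}$, then $\TV\{\cS_tU\}\le C\TV\{U\}$. If $U$ is also a Riemann datum, then $\cS_tU$ is the self-similar solution.
\item[(iv)] If $U,\tU\in\cD_{2M}$ agree on $(x_-,x_+)$, then $\cS_tU=\cS_t\tU$ on $(x_-+\hat\lambda t,\,x_+-\hat\lambda t)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use Theorem~\ref{T:stab} and Lemma~\ref{L:glimm}. Let $\cD$ be the $\Lone$-closure of the set of profiles of admissible configurations. Given $U\in\cD$, take $\nu_n$-approximate solutions $U_n$ with $\nu_n\to0$ and $U_n(0)\to U$. By Theorem~\ref{T:stab}, $U_n(t)$ converges to a limit $\cS_tU\in\cD$ that does not depend on the sequence. Since $U_n(s+\cdot)$ is again an approximate solution, $\cS$ is a semigroup. Property (i) follows from Theorem~\ref{T:stab} and the uniform bounds on the variation and on the speeds.

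By \eqref{defect} the limit is a weak solution. Also $S(U_n)_t\ge0$, because $S$ is constant across rarefaction fronts and standing fronts do not move. This proves (ii).

For (iii), note that $\cG$ is equivalent to the total variation and does not increase. For Riemann data no event occurs after the initial release.

For (iv), choose initial approximations that agree on the interval. Run the two constructions together, performing a release in both whenever one of them requires it, with a common bound on the size of the rarefaction fronts. The two approximations then coincide in the triangle.
\end{proof}

\begin{theorem}\label{T:uniq}
Let $\mu\le\mu_0$. If $X:[0,T]\to\cD_M$ is an $\Lone$-continuous entropy solution, then $X(t)=\cS_tX(0)$ for all $t\in[0,T]$.
\end{theorem}

In particular, any solution obtained by Glimm's scheme that remains in $\cD_M$ is a trajectory of $\cS$.

\begin{corollary}
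Given $M\geq 1$, there exist $\gamma_M>1$ and $L$ with the following property. For $1\le\gamma\le\gamma_M$, the $p$-system \eqref{psys} has a semigroup of entropy solutions that satisfies \eqref{goal} for all data with $(v,u,u^2/2)\in\cD_M$. Every $\Lone$-continuous entropy solution that remains in this class is one of its trajectories.
\end{corollary}

\begin{proof}
Take $\mu_1=0$ and apply Theorem~\ref{T:semi} with $M$ and with $M'$. The two semigroups agree on $\cD$, by Theorem~\ref{T:uniq} for $M'$. The action of the rules (I1)--(I3), (R) on $(v,u)$ does not involve $q$. Hence $\cS$ projects to a semigroup in the variables $(v,u)$. Lifting data with $q=0$ shows that the projected semigroup satisfies (i)--(iv). The proof of Theorem~\ref{T:uniq} uses only these properties, so it applies to the projection.
\end{proof}

\section{Basic interaction estimates}\label{S3}

\subsection{Decrease of the Glimm functional}

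Set $\xi\doteq1/\cosh G_*$ and $\sigma^\pm\doteq\max\{\pm\sigma,0\}$. In an interaction (I3), let $m\doteq\rho$ if both fronts are shocks, and $m\doteq\min\{|\sigma'|,|\sigma''|\}$ otherwise.

\begin{lemma}\label{L:same}
In (I3), with $|\sigma'|+|\sigma''|\le G_*$, one has $|\rho|\le m\le\min\{|\sigma'|,|\sigma''|\}$ and
\begin{equation}\label{pm}
0\le(\sigma')^\pm+(\sigma'')^\pm-\sigma^\pm\le2m .
\end{equation}
If $\mu=0$, then $V+\xi V^-$ decreases by at least $\xi m$.
\end{lemma}

\begin{proof}
The function $\varphi$ in \eqref{rho} is increasing. Consider first two shocks of sizes $-b,-b'$. Concavity of $H$ gives $\varphi(0)<0$, while $\varphi(b)>0$ and $\varphi(b')>0$. Hence $0<\rho<\min\{b,b'\}$. For $\mu=0$, $V$ is unchanged and $V^-$ decreases by $\rho$.

Consider next a shock $-b$ and a rarefaction $b'$. Then $\varphi(0)\ge0$ because $H'\ge1$, and $\varphi(-m)\le-2m$ because $H(s)\le s$. Since $\varphi'\le2/\xi$ on $[-m,0]$, we get $-(1-\xi)m\le\rho\le0$. For $\mu=0$, $V$ decreases by at least $2m-2|\rho|\ge2\xi m$, and $V^-$ increases by at most $|\rho|\le m$.

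In both cases \eqref{pm} follows from $\sigma=\sigma'+\sigma''+\rho$.
\end{proof}

The \emph{amount} $\Theta$ of an event is defined as
\[
|\sigma||\tau|\ \text{ in (I1)},\qquad|\sigma'\sigma''|\ \text{ in (I2)},\qquad|\sigma'\sigma''|+m\ \text{ in (I3)},\qquad V_d\ \text{ in (R)}.
\]

\begin{lemma}\label{L:glimm}
The constants in \eqref{G} can be chosen so that, for small $\mu$, the following holds. Every event decreases $\cG$ by at least $c\,\Theta$. It changes each of the measures $\sum\sigma_\alpha^\pm\delta_{x_\alpha}$ (over the moving fronts of one family) and $\sum|\tau_{j,\alpha}|\delta_{x_\alpha}$ by at most $C\Theta$ in total variation. Approximate solutions exist for all times, have finitely many events, remain admissible and satisfy \eqref{nu}.
\end{lemma}

\begin{proof}
Let first $\mu=0$. By \eqref{curves} the estimates do not depend on the base state. We have $V\le G_*$ and $V_d+V_2\le G_*/k_2$. Take
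\[
k_1=\frac{\xi}{4G_*},\qquad k_2\ll k_1,\qquad k_3=\frac{k_2^2}{2G_*}.
\]
In (I1) all sizes are preserved, $Q$ does not increase, and $Q_s$ decreases by $\Theta$. In (I2) the new standing front is trivial and $Q$ decreases by $\Theta$. In (I3) the new standing front consists of the reflected wave $\rho$ and a contact of size $\cO(1)|\sigma'\sigma''|$. By Lemma~\ref{L:same}, the change in $\cG$ is at most
\[
-\xi m+k_1\big(G_*m-|\sigma'\sigma''|\big)+(k_2+k_3G_*)\big(m+C|\sigma'\sigma''|\big)\le-c\,\Theta .
\]
In (R) the terms $V,V^-,Q,V_2$ are unchanged, and $Q_s$ increases by at most $V_dG_*/k_2$. Hence $\cG$ decreases by at least $k_2V_d/2$.

The bounds on $V$ and $V_2$ confine $(w,q)$ to a compact set that depends only on $M$. We work on a neighbourhood of this set and let $\mu$ be small. The outgoing moving fronts have the same sizes as for $\mu=0$. The sizes of the outgoing standing front differ from their isothermal values by a $C^{2,1}$ function that vanishes when $\mu=0$ and when either incoming front is trivial. The mixed second derivative of this function with respect to the two incoming sizes is Lipschitz and vanishes for $\mu=0$. The difference is therefore $\cO(1)\mu\Theta$. As $\cG$ is a Lipschitz function of the sizes, the decrease of $\cG$ persists. The statement on the measures follows from this estimate and \eqref{pm}.

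Each compulsory release lowers $\cG$ by at least $c\nu$, so there are finitely many. Between releases the number of moving fronts does not increase, and each pair of them meets at most once. Thus finitely many standing fronts are created, and each moving front crosses each of them at most once. By \eqref{pm}, interactions increase neither $N$ nor the size of a rarefaction, so \eqref{nu} is preserved.
\end{proof}

The Rankine--Hugoniot defect $e_\alpha\doteq[f]-\dot x_\alpha[U]$ vanishes at shocks. It is $\cO(1)\sigma^2$ at rarefaction fronts and $\cO(1)(|\tau_1|+|\tau_3|)$ at standing fronts. Hence
\begin{equation}\label{defect}
\sum_\alpha|e_\alpha|\le C\nu .
\end{equation}

\subsection{Periods with few interactions}

A time interval $(t_0,t_1)$ is \emph{$\eps$-quiet} if the amounts of the events in it add up to at most $\eps$. For an interval $I$, let $V_i^+(t,I)$ and $V_i^-(t,I)$ be the total strengths of the moving $i$-rarefactions and $i$-shocks in $I$.

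\begin{lemma}\label{L:geom}
Let $(t_0,t_1)$ be $\eps$-quiet, with $\eps\le1$. Let $t\in[t_0,t_1)$, $i\in\{1,3\}$, and let $I$ be a bounded interval.
\begin{enumerate}
\item[(a)] $V_i^+(t,I)\le C\big(\frac{|I|}{t-t_0}+\eps+\nu\big)$.
\item[(b)] $\min\{V_i^+(t,I),V_i^-(t,I)\}\le C\big(\frac{|I|}{t_1-t}+\eps+\nu\big)$. Moreover, $V_i^-(t,I)$ exceeds the strength of the strongest $i$-shock in $I$ by at most $C\big(\frac{|I|}{t_1-t}+\sqrt\eps+\nu\big)$.
\item[(c)] Consider the pairs in $I$ formed by a $1$-front $\alpha$ and a $3$-front $\beta$. If $t+C|I|<t_1$, the sum of $|\sigma_\alpha\sigma_\beta|$ over the pairs with $x_\beta<x_\alpha$ is at most $C\eps$. If also $t-C|I|>t_0$, the same bound holds for the sum over all pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry, take $i=1$.

\smallskip\noindent\textsc{Step 1. Weighted length of a strip.}
Let $\varpi(t,x)=\exp\big(\kappa_0(A_1(t,x)+\kappa_1\cG(t))\big)$, where $A_1$ is the total strength of the $3$-fronts and standing fronts on the left of $x$. By Lemma~\ref{L:glimm}, for large $\kappa_1$ the weight $\varpi$ does not increase at events. It also satisfies $1\le\varpi\le C$.

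Let $y(t)\le y'(t)$ be two lines that follow distinct $1$-fronts, and put $L^\pm=\int_y^{y'}\varpi^{\pm1}dx$. Let $P^+$ and $P^-$ be the total strengths of the $1$-rarefactions and $1$-shocks in the closed strip $[y,y']$. Between events, $dL^\pm/dt$ is the sum over the fronts in the strip of
\[
(\varpi^\ell)^{\pm1}\big(\dot x-\lambda_1(U^\ell)\big)+(\varpi^r)^{\pm1}\big(\lambda_1(U^r)-\dot x\big),
\]
where only the inner term is kept at $y$ and $y'$. For a $1$-front this expression is comparable to $\sigma$, by \eqref{lax}. For any other front $\dot x-\lambda_1\ge c$, and $[\lambda_1]$ is bounded by a multiple of its strength. If $\kappa_0$ is large, such a front gives a nonpositive contribution to $dL^+/dt$ and a nonnegative one to $dL^-/dt$. Therefore
\begin{equation}\label{length}
\frac{dL^+}{dt}\le CP^+-cP^-,\qquad\frac{dL^-}{dt}\ge cP^+-CP^- .
\end{equation}
At events $L^+$ does not increase and $L^-$ does not decrease.

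A rarefaction that leaves an interaction, or results from a splitting, is called a \emph{child} of the incoming rarefaction. The sizes of the children add up to at most the size of the parent. No $1$-front crosses a line of descent.

\smallskip\noindent\textsc{Step 2. Proof of (a).}
The rarefactions at time $t$ that descend from waves released after $t_0$ have total strength at most $\eps$. Group the $1$-rarefactions at time $t_0$ into maximal runs not separated by $1$-shocks. There are at most $N+1$ runs, where $N=N(t_0)$.

Let $b_k$ be the total strength, at time $t$, of the descendants of the $k$-th run that lie in $I$. Let $y,y'$ be the lines of descent of the first and the last of them. The strips of different runs are disjoint. In the $k$-th strip $P^+\ge b_k$ at all times. By \eqref{pm}, $P^-$ is at most the strength $\eps_k$ of the waves released in the strip.

If $y$ and $y'$ are the same front at some time, then $b_k\le\nu/(N+1)$ by \eqref{nu}. Otherwise \eqref{length} gives $C\,(y'(t)-y(t))\ge(t-t_0)(cb_k-C\eps_k)$. Summing over $k$ proves (a).

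\smallskip\noindent\textsc{Step 3. Proof of (b).}
Call a $1$-rarefaction in $I$ at time $t$ \emph{persistent} if it has a descendant at time $t_1-$, and fix one line of descent for it. By \eqref{pm}, the other rarefactions in $I$ have total strength at most $C\eps$.

The persistent lines divide the $1$-shocks in $I$ into at most $N=N(t)$ groups, of total strengths $b_k$. To each group we associate a strip. On each side it is bounded by the adjacent persistent line, if there is one. Otherwise it is bounded by the forward continuation of the outermost shock of the group; at a splitting we follow the child nearest to the interior. We claim that, until the two sides become the same front,
\[
P^+\le\eps_k,\qquad P^-\ge b_k-\eps_k,\qquad\text{where }\ \sum_k\eps_k\le C(\eps+\nu).
\]
Indeed, a rarefaction in the closed strip is of one of four kinds. It may descend from a non-persistent front of the strip, or from a wave released in the strip. It may descend from one of the two bounding persistent fronts, which contribute at most $2\nu/(N+1)$. Finally, it may be a bounding continuation, of size at most $\nu$, and there are at most two of these in all. The quantity $P^-$ decreases only in interactions (I3) involving a shock of the strip, and then by at most $2m$. This proves the claim.

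If the two sides never become the same front, the first inequality in \eqref{length} gives
\begin{equation}\label{bk}
b_k\le C\,\frac{y'(t)-y(t)}{t_1-t}+C\eps_k .
\end{equation}
If they do, and one side is persistent, then $P^-=0$ at that time and \eqref{bk} holds again. So if $I$ contains a persistent front, we sum \eqref{bk} and bound $V_1^-(t,I)$. Both assertions of (b) follow.

If $I$ contains no persistent front, then $V_1^+(t,I)\le C\eps$ and there is at most one group. Either \eqref{bk} holds, or the strip shrinks to one front. In the second case, let $\Pi$ be the sum of $|\sigma\sigma'|$ over the pairs of distinct $1$-shocks in the closed strip. It reaches $0$, and an event decreases it by at most $C\Theta$. Hence $\Pi(t)\le C\eps$. If $b_{\max}$ is the strength of the strongest shock, then $(V_1^--b_{\max})^2\le2\Pi(t)$. This completes the proof of (b).

\smallskip\noindent\textsc{Step 4. Proof of (c).}
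Let $Q^d(t)$ be the sum of $|\sigma_\alpha\sigma_\beta|$ over all $1$-fronts $\alpha$ and $3$-fronts $\beta$ with $x_\alpha-x_\beta>d$. The quantity $Q^0$ changes only at events, by $\cO(1)\Theta$. Since $\dot x_\alpha-\dot x_\beta\le-c_0<0$, the map $s\mapsto Q^{d-c_0s}(s)$ does not increase between events, and at events it increases by at most $C\Theta$. Thus
\[
Q^{|I|}(t)\ge Q^0(t+|I|/c_0)-C\eps\ge Q^0(t)-C\eps,
\]
\[
Q^{-2|I|}(t)\le Q^0(t-2|I|/c_0)+C\eps\le Q^0(t)+C\eps .
\]
These two inequalities give the two assertions.
\end{proof}

\section{\texorpdfstring{$\Lone$}{L1}-stability estimates -- Proof of Theorem~\ref{T:stab}}\label{S4}

Let $U,\tU$ be $\nu$-approximate solutions and put $d(t)\doteq\|U(t)-\tU(t)\|_{\Lone}$. We may assume that they have the same limits at $\pm\infty$. The bounds on the variation and on the speeds give
\begin{equation}\label{trivial}
|d(t)-d(s)|\le C|t-s| .
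\end{equation}
Fix an interval $(t_0,t_1)$, of length $T$, in which the events of $U$ and $\tU$ together have total amount at most $\eps$. We use two small parameters $\delta,\eta$, with
\begin{equation}\label{small}
\eta\ll\delta^2\ll1,\qquad\eps+\nu\le\eta^2,\qquad\mu\le\eta .
\end{equation}
We say that $U,\tU$ are \emph{close} at time $t$ if there is $\ell$ with $0<\ell\le\eta\min\{t-t_0,t_1-t\}$ such that
\begin{equation}\label{close}
\int_J|w-\tilde w|(t,x)\,dx\le\eta\ell\qquad\text{for every interval $J$ of length }2\ell .
\end{equation}
The main estimate is the following.

\begin{proposition}\label{P:main}
There are $\delta,\eta,L_1$, depending only on $M$, such that the following holds for all sufficiently small $\eps,\nu,\mu$. If $U,\tU$ are close at every time of $[s_0,s_1]\subset(t_0,t_1)$, then $d(s_1)\le L_1\big(d(s_0)+\nu T\big)$.
\end{proposition}

We prove it in \S\ref{SS:close}--\S\ref{SS:between}, and deduce Theorem~\ref{T:stab} in \S\ref{SS:end}. The constants $C,c$ below do not depend on $\delta$, $\eta$ or the parameters in the weights. We put $\varsigma_\alpha=1$ if $\alpha$ is a front of $U$, and $\varsigma_\alpha=-1$ if it is a front of $\tU$.

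\subsection{Structure of close solutions}\label{SS:close}

Take a moving shock of strength at least $\delta/2$ at some time of the period. Trace it backward, choosing the stronger incoming shock at each interaction (I3). While the outgoing strength is at least $\delta/4$, the chosen shock has strength at least $\delta/8$. The other incoming front then has strength at most $8\Theta/\delta$, and by Lemma~\ref{L:same} the traced strength changes by at most $16\Theta/\delta$. Released waves have strength at most $\eps$. Hence the trace reaches $t_0$, and the strength is always within $16\eps/\delta$ of its value at $t_0$.

At time $t_0$ there are at most $8G_*/\delta$ shocks of strength at least $\delta/4$ in the two solutions. We can therefore choose $\delta_*\in[3\delta/5,9\delta/10]$ so that no shock has strength within $c\delta^2$ of $\delta_*$ during the period. A moving front is called \emph{large} if it is a shock of strength greater than $\delta_*$, and \emph{small} otherwise.

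An interaction (I3) changes the strength of an incoming large front by at most $4\eps/\delta$. By this and the preceding trace, large fronts are neither created nor destroyed in the period. Two large fronts of one solution do not meet, since $\eps<\delta^2/4$. A small front that meets a large one has strength at most $2\Theta/\delta$.

For $i=1,3$, let $\cN_i(t,x)\doteq\sum\varsigma_\alpha\sigma_\alpha$, summed over the small $i$-fronts on the left of $x$.

\begin{lemma}\label{L:close}
Let $U,\tU$ be close at time $t$.
\begin{enumerate}
\item[(a)] The two solutions have the same number of large fronts. The $k$-th ones, located at $y_k$ and $\tilde y_k$, belong to the same family and satisfy $|y_k-\tilde y_k|<\ell/4$. Their left values of $w$ differ by $\cO(1)\eta$, and so do their right values. Within distance $\ell$ of a large front, the other moving fronts of the same solution have total strength $\cO(1)\eta$.
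\item[(b)] Call the interval between $y_k$ and $\tilde y_k$ a \emph{pair region} of their family. The pair regions are disjoint, and outside them $|z_1|+|z_3|\le C\delta$.
\item[(c)] $|\cN_i(t,x)|\le C\delta$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ have length $2\ell$. By Lemma~\ref{L:geom} and \eqref{small}, the moving fronts of either solution in $J$, apart from the strongest shock, have total strength $\cO(1)\eta$. Standing fronts contribute at most $C\nu$ to the variation of $w$. Thus, on $J$, each of $w,\tilde w$ is within $C\eta$ of a step function with at most one jump. By \eqref{close}, the $\Lone(J)$-distance of the two step functions is at most $C\eta\ell$.

Centre $J$ at a large front of one solution. If the step function of the other solution had no jump within distance $\ell/4$, the distance would be at least $\delta\ell/8$, which is impossible. Comparing the outer parts of $J$ shows that the left values and the right values agree up to $C\eta$. The sign of $[\log p]$ identifies the family, and the gap around $\delta_*$ shows that the second shock is large. Large fronts of one solution are more than $2\ell$ apart. This proves (a) and the disjointness in (b).

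Let $x$ lie outside the pair regions. If $x$ is within $\ell/2$ of some $y_k$, then $|w-\tilde w|(x)\le C\eta$ by (a). Otherwise $w$ and $\tilde w$ oscillate by at most $C\delta$ within distance $\ell/4$ of $x$, and \eqref{close} gives $|w-\tilde w|(x)\le C\delta$. Now (b) follows from \eqref{z}.

For the same $x$, write $w(x)-\tilde w(x)=\sum\varsigma_\alpha[w]_\alpha$, summed over the fronts on the left of $x$. For a small $i$-front,
\[
[w]=\big((i-2)\sigma,\,\sigma\big)+\cO(1)\big(|\sigma|^3+\mu|\sigma|\big).
\]
Each of the at most $C/\delta$ pairs of large fronts contributes $\cO(1)\eta$, and the standing fronts contribute $\cO(1)\nu$. Hence $\cN_3-\cN_1$ and $\cN_3+\cN_1$ are $\cO(1)\delta$. Inside a pair region $\cN_i$ varies by $\cO(1)\eta$, so (c) holds everywhere.
\end{proof}

\subsection{Lyapunov functional}

Let $[s,s']\subset[s_0,s_1]$ with $s'-s\le\delta T$. Consider a trapezoid with sections
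\[
I(t)=\big[x_-+\hat\lambda(t-s),\ x_+-\hat\lambda(t-s)\big],\qquad t\in[s,s'],\qquad|I(s')|=\delta T .
\]
All the following sums run over the fronts of both solutions, and $i\in\{1,3\}$.
\begin{itemize}
\item $A(t,x)$ is the total strength of the moving $1$-fronts on the right of $x$ and of the moving $3$-fronts on the left of $x$. The number of large fronts among them is $n(t,x)$.
\item $\mathcal C_1(t,x)$ and $\mathcal C_3(t,x)$ are the sums of $|\tau_2|$ over the standing fronts on the left and on the right of $x$, respectively.
\item $D_i(t,x)$ is the sum of $\varsigma_\alpha|\sigma_\alpha|$ over the small $i$-fronts on the left of $x$, minus the value of this sum at $(s,x_-)$.
\item For $x$ in the $k$-th pair region, $B(t,x)\doteq\sum\vartheta_\alpha|\sigma_\alpha|$. The sum runs over the small fronts of $U$ between $x$ and $y_k$, and those of $\tU$ between $x$ and $\tilde y_k$. Here $\vartheta_\alpha=1$ for a $3$-front on the right of its large $1$-front, or a $1$-front on the left of its large $3$-front. In all other cases $\vartheta_\alpha=-1$.
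\end{itemize}
With the convention $\sgn0=1$, define
\begin{gather}
W_0\doteq\Gamma^{n}\exp\big(\kappa A+\kappa_\cG\,(\cG(U)+\cG(\tU))\big),\qquad W_2\doteq\omega W_0,\notag\\
W_i\doteq\begin{cases}
W_0\exp\big(\kappa_c\,\mathcal C_i-\kappa'\sgn(z_i)D_i\big)&\text{outside the pair regions of family $i$},\\[2pt]
\zeta\,W_0\exp\big(\kappa_c\,\mathcal C_i+\kappa''B\big)&\text{inside them},
\end{cases}\label{W}\\
\Phi(t)\doteq\sum_{i=1}^3\int_{I(t)}W_i\,|z_i|\,dx .\notag
\end{gather}
By Lemma~\ref{L:close}(a) we have $|B|\le C\eta$. The next lemma shows that $D_i$ is small too, although it is built from sums that may be large.

\begin{lemma}\label{L:D}
On the trapezoid, $|D_i|\le C\delta$.
\end{lemma}

\begin{proof}
The base has length at most $C\delta T$, and one of $s-t_0$, $t_1-s$ is at least $T/2$. By Lemma~\ref{L:geom}(a) or (b), each solution satisfies
\begin{equation}\label{dich}
\min\{V_i^+(s,I(s)),\,V_i^-(s,I(s))\}\le C\delta .
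\end{equation}
Let $m^+(t,x)$ be the total strength of the small $i$-rarefactions of $U$ on the left of $x$, minus its value at $(s,x_-)$. Define $m^-$ in the same way for small shocks, and $\tilde m^\pm$ for $\tU$. Fronts can only leave the trapezoid through its sides, and events change these sums by $\cO(1)\Theta/\delta$. Hence, on the trapezoid,
\[
-C\eps/\delta\le m^\pm\le V_i^\pm(s,I(s))+C\eps/\delta .
\]
With \eqref{dich} this gives $m^++m^-=|m^+-m^-|+\cO(1)\delta$. The same holds for $\tU$. Therefore
\[
|D_i|\le\big|(m^+-m^-)-(\tilde m^+-\tilde m^-)\big|+C\delta=|\cN_i(t,x)-\cN_i(s,x_-)|+C\delta ,
\]
and we conclude by Lemma~\ref{L:close}(c).
\end{proof}

Let $\theta<1$ be an upper bound for $|1-k|/(1+k)$, where $k$ is the ratio of any two values of $a$. The parameters are chosen in the following order.

\medskip\noindent\textbf{Conditions ($\Sigma$).}
\begin{enumerate}
\item Choose $\beta\in(0,1]$ with $\theta e^\beta-e^{-\beta}\le-(1-\theta)/2$, then $\kappa_c$ with $\kappa_c\,\mathcal C_i\le\beta/2$, and $\omega\ll1-\theta$.
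\item Choose $\kappa\gg1$ and $\kappa'\ge2\kappa$.
\item Choose $\Gamma\gg1/\omega$, and $\zeta$ with $\zeta\,\Gamma e^{\kappa G_*}\le\omega$.
\item Choose $\delta\ll\beta/\kappa'$.
\item Choose $\kappa''\gg\kappa'/(\zeta\delta^2)$, and then $\kappa_\cG\gg(\kappa_c+\kappa'')/\delta$.
\item Choose $\eta\ll\beta/\kappa''$. Finally, take $\eps,\nu,\mu$ as in \eqref{small}, with $\mu\le\omega$ and $\mu\ll\zeta\kappa_c$.
\end{enumerate}
Here $\ll$ and $\gg$ involve only constants that depend on $M$. With these choices the exponentials in \eqref{W} lie in $[e^{-\beta},e^\beta]$. Every small front satisfies $\kappa'|\sigma|\le1$, and every small front in a pair region satisfies $\kappa''|\sigma|\le1$. All the weights lie between two positive constants that depend only on $M$.

\subsection{Analysis at interaction times}

The maps $t\mapsto z_i(t,\cdot)$ are continuous in $\Lone$. At an event, for almost every $x$, the signs of the $z_i$, the number $n$ and the pair regions are unchanged. By Lemma~\ref{L:glimm}, $A$ and $\mathcal C_i$ change by $\cO(1)\Theta$. The quantities $D_i$ and $B$ change by $\cO(1)\Theta/\delta$; the factor $1/\delta$ arises when a small front meets a large one. The sum $\cG(U)+\cG(\tU)$ decreases by at least $c\,\Theta$. By the choice of $\kappa_\cG$, no weight increases. Hence $\Phi(t+)\le\Phi(t-)$.

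When a front of $U$ crosses a front of $\tU$, the weights change only on the vanishing interval between them. So $\Phi$ is continuous at such times.

\subsection{Analysis at times between interactions}\label{SS:between}

On each side of a front $\alpha$, put
\[
g_i\doteq\lambda_i(U,\tU)-\dot x_\alpha,\qquad F_i\doteq g_iz_i .
\]
The quantities $W_i|z_i|\lambda_i$ are constant between fronts, and the sides of the trapezoid move faster than all the $\lambda_i$. Thus
\[
\frac{d\Phi}{dt}\le\sum_{x_\alpha\in I(t)}\sum_{i=1}^3E_{\alpha,i},\qquad E_{\alpha,i}\doteq\big[\,W_i\sgn(z_i)F_i\,\big].
\]
We shall prove that
\begin{equation}\label{E}
\sum_iE_{\alpha,i}\le CW_0\,\eps_\alpha,
\end{equation}
where $\eps_\alpha\doteq|e_\alpha|+\nu|\sigma_\alpha|$ for a moving front and $\eps_\alpha\doteq|\tau_1|+|\tau_3|$ for a standing front. We drop the index $\alpha$. The reflection $(x,u)\mapsto(-x,-u)$ exchanges the two acoustic families. It therefore suffices to treat $1$-fronts outside the pair regions, and pair regions of the first family.

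By \eqref{roe} we have $\big[\sum_iF_i{\bf r}_i\big]=-\varsigma e$. At a moving front this gives $|[F]|\le C|\sigma||F^\ell|+C|e|$. Using this bound and $\bar P_q=\cO(1)\mu$ in the first two components of the identity, we obtain
\begin{equation}\label{scatter}
[F_1+F_3]=\cO(1)|e|,\qquad\Big[\frac{F_1-F_3}a\Big]=\cO(1)\big(\mu|\sigma||F^\ell|+|e|\big).
\end{equation}
In particular,
\begin{equation}\label{jumpF}
|[F_1]|+|[F_3]|\le C|\sigma|\big(|F_1^\ell|+|F_3^\ell|+\mu|F_2^\ell|\big)+C|e| .
\end{equation}

We shall repeatedly use the following observation. Suppose that $g_i$ has the same strict sign on both sides of the front. Call the left side ``in'' and the right side ``out'' if $g_i>0$, and conversely if $g_i<0$. Then $E_i=W_i^{\rm out}|F_i^{\rm out}|-W_i^{\rm in}|F_i^{\rm in}|$. Let $b\in[0,1]$. If $W_i^{\rm out}\le e^{-b}W_i^{\rm in}$, or if $\sgn z_i$ changes across the front, then
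\begin{equation}\label{trans}
E_i\le W_i^{\rm out}\,|[F_i]|-\tfrac b2\,W_i^{\rm in}\,|F_i^{\rm in}| .
\end{equation}
In the second case this holds because $|F_i^{\rm out}|\le|[F_i]|$.

\subsubsection{Standing fronts}

Here $F_2=0$, so $E_2=0$. Also $F_{1}=(\Delta p-a\Delta u)/2$ and $F_3=(\Delta p+a\Delta u)/2$. The jumps of $\Delta p$ and $\Delta u$ are $\cO(1)\eps_\alpha$, and $[a]=\cO(1)(\mu|\tau_2|+\eps_\alpha)$. Since $|\Delta u|\le C(|F_1^r|+|F_3^\ell|+\eps_\alpha)$, we get
\[
|[F_1]|+|[F_3]|\le C\mu|\tau_2|\big(|F_1^r|+|F_3^\ell|\big)+C\eps_\alpha .
\]
Applying \eqref{trans} with $b=\kappa_c|\tau_2|$ gives
\[
E_1+E_3\le W_0\,(C\mu-c\,\zeta\kappa_c)\,|\tau_2|\big(|F_1^r|+|F_3^\ell|\big)+CW_0\eps_\alpha .
\]
This proves \eqref{E}.

\subsubsection{Small fronts outside the pair regions}

Let $\alpha$ be a small $1$-front. Then $g_2,g_3\ge c$ on both sides, and $W_0^r=e^{-\kappa|\sigma|}W_0^\ell$. Put
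\[
F_*\doteq F_1^r,\qquad X\doteq|F_3^\ell|+\mu|F_2^\ell| .
\]
Since $|\sigma|\le\delta$, estimate \eqref{jumpF} implies
\begin{equation}\label{J}
|[F_1]|+|[F_3]|\le C|\sigma|(|F_*|+X)+C|e|,\qquad|F_1^\ell|\le C(|F_*|+X+|e|).
\end{equation}
By \eqref{trans} with $b=\kappa|\sigma|$,
\begin{equation}\label{E23}
E_2+E_3\le W_0|\sigma|\Big(C|F_*|+(C-c\kappa)\big(|F_3^\ell|+\omega|F_2^\ell|\big)\Big)+CW_0|e| ,
\end{equation}
where we used $\mu\le\omega$.

To estimate $E_1$ we compute $g_1^r$. If $\alpha$ belongs to $\tU$, then $g_1^r=a(\tU^\ell,\tU^r)-a(U,\tU^r)$. If it belongs to $U$, then $g_1^r=a(U^\ell,U^r)-a(U^r,\tU)$. For $\mu=0$ we have $a=\sqrt{p\tilde p}$, so in both cases $g_1^r$ is a positive multiple of $-\varsigma(\Delta p)^\ell=\varsigma a^\ell(z_1^\ell-z_3^\ell)$. The correction for $\mu>0$ is $\cO(1)\mu|z^\ell|$. Therefore
\begin{equation}\label{Fstar}
\varsigma F_*=b_*\,z_1^\ell z_1^r+\cO(1)|z_1^r|X,\qquad c\le b_*\le C .
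\end{equation}
We claim that
\begin{equation}\label{E1}
E_1\le W_0\Big(-c\kappa'|\sigma||F_*|+C|\sigma|X+C|[F_1]|+C\nu|\sigma|\Big).
\end{equation}

\noindent\textbf{Case a)} $\sgn z_1^\ell=\sgn z_1^r$. Then
\[
E_1\le\sgn(z_1)\,[W_1]\,F_*+W_1^\ell\,|[F_1]|,\qquad[\log W_1]=-\kappa|\sigma|-\kappa'\varsigma\sgn(z_1)|\sigma| .
\]
Because $\kappa'\ge2\kappa$, the number $-\varsigma\sgn(z_1)[W_1]$ is positive and comparable to $\kappa'|\sigma|W_0$. By \eqref{Fstar} and Lemma~\ref{L:close}(b), $\varsigma F_*\ge|F_*|-C\delta X$. As $\kappa'\delta\le1$, we obtain \eqref{E1}.

\smallskip\noindent\textbf{Case b)} The sign changes and $\alpha$ is a shock. Then $|z_1^\ell|+|z_1^r|\le C|\sigma|$, and
\begin{equation}\label{opp}
E_1\le\sgn(z_1^r)\,(W_1^r+W_1^\ell)\,F_*+W_1^\ell\,|[F_1]| .
\end{equation}
For $\mu=0$ we have $z_1=\frac12\Delta u-\sinh(\frac12\Delta\log p)$. Across a $1$-shock $u$ decreases and $p$ increases, so $\varsigma[z_1]\ge c|\sigma|$. This remains true for small $\mu$. Hence $\sgn z_1^r=\varsigma$. By \eqref{Fstar}, $\varsigma F_*\le-|F_*|+C|\sigma|X$. Since $\kappa'|\sigma|\le1$, we obtain \eqref{E1}.

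\smallskip\noindent\textbf{Case c)} The sign changes and $\alpha$ is a rarefaction. Now \eqref{Fstar} gives $|F_*|\le C\nu|\sigma|+C|\sigma|X$, and \eqref{E1} follows from \eqref{opp}.

\smallskip
Adding \eqref{E23} and \eqref{E1}, and using \eqref{J}, we find
\[
\sum_iE_i\le W_0|\sigma|\Big((C-c\kappa')|F_*|+(C-c\kappa)\big(|F_3^\ell|+\omega|F_2^\ell|\big)\Big)+CW_0\eps_\alpha .
\]
This proves \eqref{E}.

\subsubsection{Small fronts inside a pair region}

Consider a pair region of the first family. Let $p_-<p_+$ be the pressures on the left and on the right of one of its two shocks, so that $p_+/p_-\ge e^{\delta/2}$. By Lemma~\ref{L:close}(a), inside the region the value of $w$ for one solution is within $C\eta$ of the left value, and for the other solution it is within $C\eta$ of the right value. Hence
\[
|z_1|\ge c\delta,\qquad\lambda_1(U,\tU)=-\sqrt{p_-p_+}+\cO(1)\eta .
\]
There are three possibilities for a small front $\alpha$ in the region.
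\begin{itemize}
\item It lies on the left of the large front of its own solution. Then $\dot x\ge-p_--C\eta$, so $g_1\le-c\delta$. Also $[B]=|\sigma|$.
\item It is a $1$-front on the right of that large front. Then $\dot x=-p_++\cO(1)\eta$, so $g_1\ge c\delta$. Also $[B]=-|\sigma|$.
\item It is a $3$-front on the right of that large front. Then $g_1\le-c$ and $[B]=|\sigma|$.
\end{itemize}
In each case $B^{\rm out}=B^{\rm in}-|\sigma|$ and $|F_1^{\rm in}|\ge c\delta^2$. By \eqref{trans} with $b=(\kappa''-\kappa)|\sigma|$,
\[
E_1\le W_0\big(C-c\,\zeta\kappa''\delta^2\big)|\sigma|+CW_0|e| .
\]
For $i=2,3$, the jumps of $z_i$ and $g_i$ are $\cO(1)|\sigma|$. Either $[W_i]=\cO(1)\kappa'|\sigma|W_0$, or $z_i$ changes sign and is $\cO(1)|\sigma|$ on both sides. Thus $E_2+E_3\le C\kappa'|\sigma|W_0$, and the choice of $\kappa''$ gives \eqref{E}.

\subsubsection{Large fronts}

For a large $1$-front we have $e=0$ and $W_0^\ell=\Gamma e^{\kappa|\sigma|}W_0^r$. On both sides $g_2,g_3>0$, and $\dot x=-\sqrt{p_-p_+}+\cO(1)\eta$.

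Suppose that $\alpha$ is the left end of its pair region. On its left $\lambda_1=-p_-+\cO(1)\eta$, so $g_1^\ell>0$ as well. Since $|F^r|\le C|F^\ell|$,
\[
\sum_iE_i\le W_0^r\,(C-c\,\omega\Gamma)\,|F^\ell|\le0 .
\]

Suppose that $\alpha$ is the right end. On its right $\lambda_1=-p_++\cO(1)\eta$, so $g_1^r<0$. With $k=a^r/a^\ell$, relations \eqref{scatter} give
\[
F_3^r=\frac{1-k}{1+k}\,F_1^r+\frac{2k}{1+k}\,F_3^\ell+\cO(1)\mu|F^\ell|,\qquad F_1^\ell=F_1^r+F_3^r-F_3^\ell .
\]
Put $Y\doteq|F_1^r|+|F_2^\ell|+|F_3^\ell|$. For small $\mu$ it follows that
\[
|F^\ell|+|F^r|\le CY,\qquad|F_3^r|\le\theta|F_1^r|+2|F_3^\ell|+C\mu Y .
\]
The weight $W_1^\ell$ contains the factor $\zeta$. Therefore
\[
\frac1{W_0^r}\sum_iE_i\le(\theta e^\beta-e^{-\beta})|F_1^r|+(2e^\beta-\Gamma e^{-\beta})|F_3^\ell|-\omega\Gamma|F_2^\ell|+C\big(\mu+\omega+\zeta\Gamma e^{\kappa G_*}\big)Y .
\]
The last term is at most $C\omega Y$. By Conditions ($\Sigma$), the right-hand side is nonpositive. This completes the proof of \eqref{E}.

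\begin{proof}[Proof of Proposition~\ref{P:main}]
Cover the line at time $s'$ by consecutive intervals of length $\delta T$. The corresponding trapezoids overlap at most $2+2\hat\lambda$ times. On each of them $\Phi$ does not increase at events, and its derivative is bounded by \eqref{E}. By \eqref{nu} and \eqref{defect}, $\sum_\alpha\eps_\alpha\le C\nu$. The weights are bounded above and below, so summation over the trapezoids gives
\[
d(s')\le C_*\big(d(s)+\nu(s'-s)\big),
\]
where $C_*$ depends only on $M$. We iterate this at most $1+1/\delta$ times.
\end{proof}

\subsection{Conclusion of the proof}\label{SS:end}

To start the estimate we need to know that the solutions become close. The next lemma is proved in Appendix~\ref{SA}.

\begin{lemma}\label{L:start}
For every $\eta\in(0,1)$ there exist $\Lambda\ge2$ and $\eps_0>0$ such that, if $\eps,\nu,\mu\le\eps_0$, then $U,\tU$ are close at every time $t_0+r$ with $r>0$ and $\Lambda\,d(t_0)\le r\le T/\Lambda$.
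\end{lemma}

Fix $\eta$ and $L_1$ from Proposition~\ref{P:main}, and then $\Lambda$ from Lemma~\ref{L:start}. Fix $\eps,\nu_0,\mu_0$ small enough for both statements. Put
\[
h\doteq d(t_0)+\nu T,\qquad L_2\doteq L_1(2+C\Lambda),
\]
with $C$ as in \eqref{trivial}. Choose $\Lambda'\ge\Lambda$ with $\Lambda'\gg L_2/\eta^2$. We claim that
\begin{equation}\label{period}
d(t_1)\le L_3\,h ,
\end{equation}
where $L_3$ depends only on $M$.

If $T\le2\Lambda\Lambda'h$, this follows from \eqref{trivial}. Otherwise put $s_0=t_0+\Lambda h$ and $s_1=t_1-\Lambda'h$. By \eqref{trivial}, $d(s_0)\le(1+C\Lambda)h$. On $[s_0,\,t_0+T/\Lambda]$ the solutions are close by Lemma~\ref{L:start}. At a time $t\in[t_0+T/\Lambda,\,s_1]$ they are close, with $\ell=\eta\Lambda'h$, provided that $d(t)\le2L_2h$. On the other hand, as long as they have been close since $s_0$, Proposition~\ref{P:main} gives $d(t)\le L_2h$. Since $d$ is continuous, they remain close up to $s_1$, and $d(s_1)\le L_2h$. One more application of \eqref{trivial} proves \eqref{period}.

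By Lemma~\ref{L:glimm}, the total amount of all events in $U$ and $\tU$ is at most $C$. Given $t>0$, we divide $[0,t]$ successively into maximal open intervals in which the total amount is at most $\eps$. Each of them but the last, together with its right end point, carries an amount greater than $\eps$. Hence there are at most $1+C/\eps$ intervals. Applying \eqref{period} on each of them proves Theorem~\ref{T:stab}. \qed

\section{Uniqueness -- Proof of Theorem~\ref{T:uniq}}\label{S5}

A weak solution with uniformly bounded variation is Lipschitz continuous in time with values in $\Lone$. We may therefore use the error formula \cite[Theorem~2.9]{B}, valid for any Lipschitz semigroup and any Lipschitz curve in its domain:
\begin{equation}\label{err}
\|X(t)-\cS_tX(0)\|_{\Lone}\le L\int_0^t\liminf_{h\to0+}\frac{\|X(s+h)-\cS_hX(s)\|_{\Lone}}h\,ds .
\end{equation}
We also use \cite[Theorem~2.6]{B}. For almost every $s$ and every $y$, the rescalings of $X$ at $(s,y)$ converge to a function $R_y$ that takes the values $X(s,y\pm)$ on the two sides of a line. The convergence holds in $\Lone_{\rm loc}$ of the plane, and also in the sense that
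\begin{equation}\label{blow}
\int_{|x-y|<\hat\lambda h}|X(s+h,x)-R_y(h,x-y)|\,dx=o(h).
\end{equation}
The limit $R_y$ is an entropy solution, so it is the solution of its Riemann problem. Fix such a time $s$ that is also a Lebesgue point of $t\mapsto\TV\{X(t)\}$. We show that the integrand in \eqref{err} vanishes at $s$.

Given $\eta>0$, choose finitely many points $y_j$ so that $X(s)$ has variation at most $\eta$ on each of the complementary open intervals $J_k$. Let $J_k(h)$ be obtained from $J_k$ by moving each finite end point inward by $\hat\lambda h$. Let $V_k(h)$ be the variation of $X(s+h)$ on $J_k(h)$.

By lower semicontinuity, $\liminf_{h\to0}V_k(h)\ge V_k(0)$. By \eqref{blow}, the variation of $X(s+h)$ on $\{|x-y_j|\le\hat\lambda h\}$ has lower limit at least the jump of $X(s)$ at $y_j$. These lower bounds add up to $\TV\{X(s)\}$. Since $s$ is a Lebesgue point,
\begin{equation}\label{Vk}
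\int_0^h|V_k(h')-V_k(0)|\,dh'=o(h).
\end{equation}

On $\{|x-y_j|<\hat\lambda h\}$, the function $\cS_hX(s)$ is also within $o(h)$ of $R_{y_j}$ in $\Lone$. To see this, replace $X(s)$ by $X(s,y_j\pm)$ outside $\{|x-y_j|<2\hat\lambda h\}$, and apply Theorem~\ref{T:semi}(i), (iii) and (iv).

On $J_k(h)$, fix a value $U_k$ of $X(s)$ in $J_k$. Let $X^\flat$ solve $X^\flat_t+Df(U_k)X^\flat_x=0$ with $X^\flat(s)=X(s)$. For any BV weak solution $Z$ of \eqref{euler} with $Z(s)=X(s)$, Duhamel's formula gives
\[
\|(Z-X^\flat)(s+h)\|_{\Lone(J_k(h))}\le C\int_0^h\sup_{J_k(h')}|Z(s+h')-U_k|\cdot\TV\{Z(s+h');J_k(h')\}\,dh' .
\]
For $Z=X$ the supremum is at most $V_k(h')+\eta+o(1)$. By \eqref{Vk}, the right-hand side is then at most $C\eta V_k(0)h+o(h)$. For $Z(s+h)=\cS_hX(s)$ the same bound follows from Theorem~\ref{T:semi}(iii) and (iv), applied to the restriction of $X(s)$ to $J_k$ extended by constants.

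Summing over $j$ and $k$, we obtain $\|X(s+h)-\cS_hX(s)\|_{\Lone}\le C\eta h+o(h)$. Since $\eta$ is arbitrary, the theorem follows. \qed

\appendix
\section{Quiet solutions with nearby initial data}\label{SA}

\begin{proof}[Proof of Lemma~\ref{L:start}]
Taking $\ell=\eta r$ in \eqref{close}, it suffices to prove that
\[
\int_J|w-\tilde w|(t_0+r,x)\,dx\le\eta^2r\qquad\text{whenever }|J|\le2r .
\]
Suppose that this fails for every choice of $\Lambda$ and $\eps_0$. The class of approximate solutions is invariant under translations and dilations of $(t,x)$. We thus find pairs $U_n,\tU_n$, with $\mu_n,\nu_n\to0$, that are $\eps_n$-quiet on $(0,T_n)$, where $\eps_n\to0$ and $T_n\to\infty$, and that satisfy
\begin{equation}\label{contra}
\|U_n(0)-\tU_n(0)\|_{\Lone}\to0,\qquad\int_{-1}^1|w_n-\tilde w_n|(1,x)\,dx>\eta^2 .
\end{equation}
By Helly's theorem we may assume that the $(v,u)$-components converge in $\Lone_{\rm loc}$, for every $t\ge0$. The limits $Z,\widetilde Z$ are BV weak solutions of \eqref{psys} with $\gamma=1$ and have the same initial datum. They are Lipschitz in time with values in $\Lone$, so their limits $Z_\pm$ at $\pm\infty$ do not depend on $t$. We show that $Z$ is determined by $Z(0)$, which contradicts \eqref{contra}.

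Along a subsequence, the measures $\sum|\sigma_\alpha|\delta_{x_\alpha}$ of the moving $i$-fronts of $U_n(0)$ converge weakly to measures $m_i$, $i=1,3$. By the first part of Lemma~\ref{L:geom}(c), there is $\bar x\in[-\infty,\infty]$ such that $m_1$ is supported in $\{x\le\bar x\}$ and $m_3$ in $\{x\ge\bar x\}$. We take $\bar x$ finite. Otherwise only one family is present, and the corresponding half of the argument applies on the whole line.

The $1$-fronts move to the left and the $3$-fronts to the right, with speeds between $c$ and $\hat\lambda$ in absolute value. Events change their strengths by $\cO(1)\eps_n$ in total. Hence, at time $t>0$, the $1$-fronts have vanishing strength on compact subsets of $\{x>\bar x-ct\}$. The same holds for the $3$-fronts on compact subsets of $\{x<\bar x+ct\}$. In particular, $Z(t)$ equals a constant $Z_m$ near $\bar x$.

By Lemma~\ref{L:geom}(b), on any bounded interval the fronts of one family are, up to a vanishing error, either all rarefactions or a single shock. So on $\{x<\bar x\}$ the profile $Z(t)$ either is a single $1$-shock or runs monotonically along a $1$-rarefaction curve, from $Z_-$ to $Z_m$. Similarly, on $\{x>\bar x\}$ it is a $3$-wave from $Z_m$ to $Z_+$. Thus $Z_m$ is the middle state of the Riemann problem $(Z_-,Z_+)$. This state and the types of the two waves depend only on $Z_\pm$.

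Let $Z^1$ be equal to $Z$ for $x<\bar x$ and to $Z_m$ for $x>\bar x$, and define $Z^3$ symmetrically. Both are weak solutions. They take values in the $1$-wave and in the $3$-wave of the Riemann solution, respectively, and these two sets meet only at $Z_m$. Therefore $Z^1(0)$ and $Z^3(0)$ are determined by $Z(0)$.

If the $1$-wave is a shock, the Rankine--Hugoniot condition determines $Z^1$ from $Z^1(0)$. If it is a rarefaction, then $u-\log v$ is constant in $Z^1$, and $v$ solves the scalar law $v_t-(\log v)_x=0$. By Lemma~\ref{L:geom}(a), $v$ is locally Lipschitz for $t>0$. It is therefore the Kruzhkov solution, and $Z^1$ is again determined by $Z^1(0)$. The same applies to $Z^3$, and $Z=Z^1+Z^3-Z_m$. Hence $Z=\widetilde Z$.
\end{proof}

\end{document}
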